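\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\val}{\operatorname{val}}

\title{Extinction times and optimal immunisation for the\\ contact process on arbitrary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The duration of a contact process epidemic is understood on stars, on regular trees and on some other special families of trees. We determine it on every tree, up to a universal constant factor in the infection rate $\lambda\le 1$: it is given by the generating function of subtrees with weight $\lambda^2$ on each edge. As a consequence, one sweep from the leaves finds a set of vertices to immunise which is optimal up to such a factor. We also obtain the order of the local survival threshold of every Galton--Watson tree and every periodic tree.
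\end{abstract}

\section{Introduction}

An infection with a small transmission rate persists when some part of the population stores it. Individuals with many contacts are the obvious reservoirs, which is the reason for immunising them first. But a group of moderately connected individuals can store the infection for much longer than one highly connected individual, even if its members are not neighbours. To decide whom to immunise, one would like to know which shapes act as reservoirs, and for how long.

We answer this question for the contact process on trees, with no assumption on the tree. After recalling the model and stating the result, we return to immunisation.

In the contact process $(\xi_t)$, each infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. Write $P_t(x,v)$ for the probability that $v$ is infected at time $t$ when only $x$ is infected initially, and
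\[
G(x,v)=\int_0^\infty P_t(x,v)\,{\rm d}t
\]
for the Green function. On a finite graph, write $\zeta$ for the extinction time when every vertex is infected initially.

On a star with $k\gg\lambda^{-2}$ leaves the centre stays infected for a total time $e^{\Theta(\lambda^2k)}$ \cite{Pem,HDper}, and the extinction time is also known on truncated regular trees \cite{CMMV}. The available results for general trees are one-sided.
\begin{itemize}
\item Extinction is fast if $\lambda$ is below the inverse of the spectral radius \cite{GMT}. This excludes any vertex of degree larger than $\lambda^{-2}$.
\item The recursion of Bhamidi, Nam, Nguyen and Sly \cite{BNNS} bounds the survival time on every tree, but gives $e^{\lambda k}$ on the star. It is refined in \cite{NNS} for Galton--Watson trees with concentrated offspring. M\'enard and Singh \cite{MS} give another sufficient condition for extinction, by merging nearby reservoirs.
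\item Lower bounds for general trees are proved in \cite{MMVY,SV}, but only for $\lambda$ above the critical value of $\mathbb Z$.
\end{itemize}
Fernley and Jacob \cite{FJ} study immunisation by degree on power-law Galton--Watson trees. They point to groups of nearby large vertices as the obstacle to a complete result.

For a vertex $o$ of a tree or forest and $a>0$, define
\[
Z_o(a)=\sum_{H\ni o}a^{|E(H)|},\qquad Z_*(a)=\sup_o Z_o(a),
\]
where the sum is over all finite subtrees containing $o$, including $\{o\}$. If the tree is rooted and $Z^\downarrow_z$ denotes the same sum in the tree $T_z$ formed by $z$ and its descendants, then
\begin{equation}\label{eq_recursion}
Z^\downarrow_z=\prod_{x\text{ child of }z}\big(1+aZ^\downarrow_x\big).
\end{equation}
Our main result is that this one recursion accounts for all reservoirs.

\begin{theorem*}
There is a universal constant $c>0$ such that the following hold for all $\lambda\in(0,1]$.
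\begin{enumerate}
\item For every vertex $o$ of every locally finite tree,
\[
\tfrac1{15}Z_o(c\lambda^2)\;\le\; G(o,o)\;\le\;\Big(\sum_vG(o,v)^2\Big)^{1/2}\le\; Z_o(5\lambda^2)^{1/2}.
\]
\item For every forest with $n$ vertices,
\[
\tfrac1{15}Z_*(c\lambda^2)\;\le\;\E\zeta\;\le\;8\,Z_*(20\lambda^2)\log(n+1).
\]
\end{enumerate}
\end{theorem*}

\begin{remark}
The logarithm in (ii) cannot be removed, because every vertex must recover at least once. An exact version of (i) would have to compute the critical value of $\mathbb Z$, so some loss in $\lambda$ is to be expected. The constant $c$ given by our proof is very small.
\end{remark}

\begin{remark}
Unfolding the recursion of \cite{BNNS} gives the upper bound $Z_o(\lambda)$. The theorem replaces $\lambda$ by $\lambda^2$, and shows that the bound is then correct on every tree. The lower bound is the main part of the work.
\end{remark}

\subsubsection*{Optimal immunisation}

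To immunise a vertex is to delete it. Given a finite tree and a target time $t\ge1$, choose any root and set $a=40\lambda^2$. Sweep from the leaves to the root, computing \eqref{eq_recursion} over the children which have not been immunised, and immunise $z$ whenever the result exceeds $t$. This takes a linear number of arithmetic operations.

\begin{corollary}
Let $S$ be the set immunised by the sweep on a tree with $n$ vertices. Put $\lambda'=\sqrt{40/c}\,\lambda$ and suppose $\lambda'\le1$.
\begin{enumerate}
\item After immunising $S$, the process with rate $\lambda$ has $\E\zeta\le16\,t\log(n+1)$.
\item After immunising any set of fewer than $|S|$ vertices, the process with rate $\lambda'$ has $\E\zeta\ge t/15$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the remaining forest, a subtree containing $v$ whose top vertex is $j$ generations above $v$ has at least $j$ edges. Hence $Z_v(a/2)\le\sum_{j\ge0}2^{-j}t=2t$, which gives (i). For (ii), consider each $z\in S$ together with the descendants still attached to it when it was immunised. These subtrees are disjoint and each has $Z_z(a)>t$. A smaller set misses one of them.
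\end{proof}

\subsubsection*{Galton--Watson trees and periodic trees}

Let $\lambda_2$ be the threshold for \emph{local survival}, meaning that with positive probability the root is infected at arbitrarily large times. On a Galton--Watson tree it is positive exactly when the offspring distribution has an exponential moment \cite{HDgw,BNNS}. On periodic trees, Pemantle \cite{Pem} gave upper and lower bounds of different orders. The asymptotics are now known when one degree dominates the others \cite{HDper} and when all degrees grow in fixed proportions \cite{Fer}. We find the order in all cases.

Call a random locally finite rooted tree \emph{self-similar} if for some $p\ge1$ generation $p$ has mean size larger than $1$ and, given the first $p$ generations, its vertices carry independent copies of the tree. This includes supercritical Galton--Watson trees and periodic trees other than the ray.

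\begin{corollary}\label{cor_local}
For a self-similar tree let $a_c=\sup\{a\ge0: Z_o(a)<\infty\text{ a.s.}\}$. Then
\[
\sqrt{a_c/5}\;\le\;\lambda_2\;\le\;2\sqrt{a_c/c}.
\]
\end{corollary}

\begin{remark}
This locates the second transition left aside in \cite{FJ}. Take offspring $D=X\mathbf 1_{X\le m}$, where $\P(X\ge k)\sim c_Xk^{2-\tau}$ and $2<\tau\le3$, and let $a=\rho\, m^{-1}\log m$ with $m$ large. For small $\rho$ we have $\E(1+2a)^D\le1+2am^{2\rho}\,\E D\le2$, so $\E Z_o(a)\le2$ by \eqref{eq_recursion}. On the other hand, for small fixed $\varepsilon$ the vertices with at least $\varepsilon m$ children form a supercritical branching process, and a ray of them makes $Z_o(a)$ infinite when $\rho$ is large. So local survival begins at a truncation level $m=\Theta(\lambda^{-2}\log\frac1\lambda)$.
\end{remark}

\begin{remark}
Our results concern returns of the infection. They do not determine the threshold for global survival on a general infinite tree.
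\end{remark}

\subsubsection*{Organisation of the paper}

Section~\ref{sec_overview} gives the heuristics and Section~\ref{sec_upper} proves the upper bounds. The lower bound occupies Sections~\ref{sec_hubs}, \ref{sec_line} and~\ref{sec_networks}, which treat in turn a single reservoir, reservoirs along a line, and reservoirs on a tree. Corollary~\ref{cor_local} is proved in Section~\ref{sec_local}, and Appendix~\ref{appendix} contains an estimate for a single vertex.

\section{Overview}\label{sec_overview}

\subsection{The graphical representation}

We construct the process from Poisson recovery marks and infection arrows, as in \cite[Part I.1]{Lig}. Deleting vertices or discarding infections can only decrease it. The matrix $P_t$ is symmetric by duality, and $P_{s+t}\le P_sP_t$ entrywise by additivity. As $e^{-1}(1-e^{-\lambda})\ge\lambda/5$, for vertices $x,v$ at distance $d$ we have
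\begin{equation}\label{eq_path}
\P_x(v\text{ is infected by time }d)\ge(\lambda/5)^d.
\end{equation}
Both $G$ and $Z$ are increasing limits of their values on finite subtrees, so in proving the theorem we assume that the tree is finite. The letter $C$ denotes absolute constants.

\subsection{Reinfection and subtrees}

An infection which leaves $o$ and returns to it crosses every edge it uses in both directions. This suggests the weight $\lambda^2$. For the star we get $Z_o(a)=(1+a)^k$. For two stars at distance $d$ we get roughly $e^{ak}+a^de^{a(k+k')}$, so the second star helps when its lifetime pays for the journey, and then the lifetimes multiply. On the $d$-ary tree $Z_o(a)$ diverges at $a\asymp1/d$, in agreement with $\lambda_2\asymp d^{-1/2}$.

For the upper bound, \cite{BNNS} keep a vertex infected until its whole subtree is healthy. We instead look into the future, and keep it infected only while its subtree holds an infection which is going to return.

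\subsection{Survival strategies}

Multiplying $\lambda$ by a constant raises all lifetimes to a large power. We use this freedom to show that only two strategies are needed.
\begin{enumerate}
\item A vertex is constantly reinfected by many children, each of which is a short-lived reservoir of the same kind. We call this a \emph{hub}. Its \emph{weight} is a lower bound on the logarithm of its lifetime.
\item Hubs are placed on a subtree $H$, and their total weight exceeds $C|H|\log\frac1\lambda$. We call this a \emph{network}.
\end{enumerate}
The difficulty is to show that the lifetimes in a network multiply. It can happen that no two of its hubs are able to sustain each other directly, and that they communicate only by relaying through smaller hubs on many different scales. A depth-first tour of $H$ reduces this to a problem on a line, which we solve by an induction on scales.

\section{General upper bounds}\label{sec_upper}

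\subsection{The Green function}

Root the tree at $o$, give $o$ an artificial parent, and evaluate $Z^\downarrow$ at $a=5\lambda^2$. For a vertex $z$, call the arrows from its parent \emph{entries} and the arrows to its parent \emph{exits}. The \emph{cluster} of an entry is the set of space-time points reached from it by infection paths in $T_z$.

A \emph{busy period} of $z$ begins with an entry. We reveal its cluster, and as long as the next entry precedes the last exit from the revealed clusters, we reveal the cluster of that entry too. The period ends at this last exit, and has length zero if there is none. Let $b_z$ be $\lambda$ times its mean length, and let $\hat G_z(v)$ be the mean time which $v$ spends in the revealed clusters. Then $\hat G_z(v)$ is at least the Green function $G_z(v)$ from $z$ to $v$ in $T_z$.

We will replace overlapping infections by independent ones, in the spirit of \cite{HDper,FJ}.

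\begin{lemma}\label{lem_copies}
Suppose we reveal clusters $\cC_1,\cC_2,\dots$ of successive entries, and that before each one we may, depending on what we have seen, switch to a fresh independent copy of the marks in $T_z$. This can be coupled with a single graphical representation in which, for every $l$, the clusters of the first $l$ entries lie in $\cC_1\cup\dots\cup\cC_l$ and have no exits other than those of $\cC_1,\dots,\cC_l$.
\end{lemma}

\begin{proof}
Regard an arrow as a mark on the time line of its tail. Give each space-time point the marks of the copy used for the first $\cC_j$ containing it, and give the remaining points independent marks. A cluster is revealed by following time lines from one mark to the next. So each piece of time line is taken from an unexamined part of a Poisson process, at a position determined by earlier information. By lack of memory, the assembled marks form a graphical representation. At a point first contained in $\cC_j$, an infection path sees the marks which built $\cC_j$. It therefore cannot leave the union, and any exit it takes there is an exit of $\cC_j$.
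\end{proof}

Put $f_x=(1+4\lambda^2Z^\downarrow_x)^{1/2}$. For $v\in T_z$ define
\[
\Pi_z(v)=\lambda^{d(z,v)}\prod_x f_x,
\]
with the product over the vertices $x\in T_z$ which are adjacent to the path from $z$ to $v$ but not on it.

\begin{proposition}\label{prop_upper}
For every $z$ we have $\sum_v\Pi_z(v)^2\le Z^\downarrow_z$, as well as $\hat G_z\le\Pi_z$ and $1+b_z\le f_z$.
\end{proposition}

\begin{proof}
Assume the three claims for the children $x$ of $z$. The first claim follows from
\[
\sum_v\Pi_z(v)^2\le\prod_xf_x^2+\sum_x\lambda^2Z^\downarrow_x\prod_{x'\ne x}f_{x'}^2\le\prod_x\big(f_x^2+\lambda^2Z^\downarrow_x\big)=Z^\downarrow_z.
\]

For each child $x$, run successive busy periods from time $0$, each with a fresh copy of the marks. The children then alternate independently between busy periods and idle periods of law $\operatorname{Exp}(\lambda)$, so the probability that all are idle tends to $\prod_x(1+b_x)^{-1}$. Let $\sigma$ be the first recovery mark of $z$ at which all are idle. The whole system regenerates at $\sigma$, and so by the renewal theorem
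\[
\E\sigma=\prod_x(1+b_x)\le\Pi_z(z).
\]
Busy periods of $x$ begin at long-run rate $\lambda/(1+b_x)$, so the mean number of them before $\sigma$ is $\lambda\prod_{x'\ne x}(1+b_{x'})$.

By Lemma~\ref{lem_copies}, infection paths in $T_z$ cannot leave the union of $\{z\}\times[0,\sigma)$ and the clusters of these busy periods. A busy period of $z$ beginning at time $0$ thus stays in this union and ends by time $\sigma$. Hence $\hat G_z(z)\le\E\sigma$ and $b_z\le\lambda\E\sigma$. For $v\in T_x$, Wald's identity gives
\[
\hat G_z(v)\le\lambda\,\hat G_x(v)\prod_{x'\ne x}(1+b_{x'})\le\Pi_z(v).
\]
This proves the second claim, and also $b_z\le\sqrt y$ with $y=\lambda^2Z^\downarrow_z$.

For another bound on $b_z$, let $R$ be the time from a single entry to the last exit of its cluster, or $0$ if there is none. An infection at $v$ produces on average $\lambda G_z(v)$ exits, by duality. So, summing over the infected vertices at time $t$ and integrating,
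\[
\E R=\int_0^\infty\P(R>t)\,{\rm d}t\le\lambda\sum_vG_z(v)^2\le\lambda Z^\downarrow_z.
\]
Apply Lemma~\ref{lem_copies} with a fresh copy for every entry. The busy period of $z$ is then at most that of an $M/G/\infty$ queue with arrival rate $\lambda$ and service time $R$, which has mean $(e^{\lambda\E R}-1)/\lambda$. Thus $1+b_z\le e^y$. The third claim follows because $e^{2y}\le1+4y$ for $y\le\frac12$, and $(1+\sqrt y)^2\le1+4y$ for $y\ge\frac12$.
\end{proof}

Taking $z=o$ gives the upper bound in part (i) of the theorem.

\subsection{The extinction time}

Write $\Pi(x,v)$ for $\Pi_x(v)$ in the tree rooted at $x$, and $\Pi'$ for the same quantity at rate $2\lambda$. If $u$ lies on the path from $x$ to $v$, then every branch off this path is a branch off one of its two halves. Therefore
\[
G(x,v)\le\Pi(x,v)\le2^{-d(x,v)}\,\Pi'(u,x)\,\Pi'(u,v).
\]
We now argue as in Haagerup's inequality for free groups \cite{Haa}. Fix a root in each component. Let $M_j(u,v)$ equal $\Pi'(u,v)$ if $v$ is a descendant $j$ generations below $u$, and $0$ otherwise. The rows of $M_j$ have disjoint supports, so its operator norm on $\ell^2$ is at most $Z_*(20\lambda^2)^{1/2}$. Taking for $u$ the last common ancestor of $x$ and $v$, we see that $G\le M^{\mathsf T}M$ entrywise, where $M=\sum_j2^{-j}M_j$. Hence $\|G\|\le K:=4Z_*(20\lambda^2)$.

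From $P_{s+t}\le P_sP_t$ we get $\int_0^\infty\frac{t^j}{j!}P_t\,{\rm d}t\le G^{j+1}$ entrywise. As $\P(\zeta>t)\le\sum_{x,v}P_t(x,v)$, it follows that
\[
\E e^{\zeta/2K}\le1+\sum_{j\ge0}\frac{nK^{j+1}}{(2K)^{j+1}}=1+n.
\]
Jensen's inequality gives the upper bound in (ii). Since $\E\zeta\ge G(o,o)$ for every $o$, only the lower bound in (i) remains.

\section{Hubs}\label{sec_hubs}

From now on $L=\log\frac1\lambda$, and $A\ge200$ is an absolute constant which is fixed in Section~\ref{ssec_find}. We assume $\lambda\le\lambda_0$, with $\lambda_0$ small depending on $A$. This is no restriction, as we may replace $\lambda$ by $\lambda_0\lambda$ and $c$ by $c\lambda_0^2$. The constants $C$ do not depend on $A$.

\begin{definition}\label{def_hub}
A single vertex is a \emph{hub} of weight $0$. A hub of weight $w\le AL/2$ is called \emph{moderate}, and its \emph{class} is $\lfloor\min(w,L)\rfloor$. Join a new root to the roots of $M$ moderate hubs of the same class $j$. The result is a hub of weight
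\[
w=\lambda^2e^jM/300,\qquad\text{provided that }w\ge100\,e^{j/4}.
\]
A hub is \emph{big} if its weight is at least $100L$.
\end{definition}

\subsection{A test function}

The following construction iterates the exponential test functions used on stars in \cite{Pem,HDper}. Write $\cL$ for the generator of the process on the hub, and $\xi(z)\in\{0,1\}$ for the state of $z$.

\begin{lemma}\label{lem_psi}
A hub with root $z$ and weight $w$ carries a nonincreasing function $\psi$ from configurations to $[0,1]$, such that $\psi(\varnothing)=1$, infecting a healthy root multiplies $\psi$ by at most $\frac12$, and
\begin{equation}\label{eq_drift}
\cL\psi\le\big(e^{-w}-4w\psi\big)\,\xi(z).
\end{equation}
If the hub is moderate, then from any configuration $\xi$ the root is infected by time $L$ with probability at least $\lambda(1-\psi(\xi))$.
\end{lemma}

\begin{proof}
For a single vertex take $\psi=1-\xi(z)$. Otherwise let $\psi_x$ be the functions of the $M$ children, put $p=\lambda e^j/8\in[\lambda/8,1/8]$, and set
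\begin{equation}\label{eq_psi}
\psi=2^{-\xi(z)}\prod_x\big(1-p(1-\psi_x)\big).
\end{equation}
As $\cL\psi_x\le e^{-j}\xi(x)$, transitions inside the hub of $x$ contribute at most $\lambda\xi(x)/7$ to $\cL\psi/\psi$. If $z$ is healthy, its infection by $x$ contributes $-\lambda\xi(x)/2$, and so $\cL\psi\le0$.

Suppose $z$ is infected, and let $y/\lambda$ be the number of children with $\psi_x\le\frac12$. These include all infected children, and $\psi\le e^{-y/16}$. Infection of any other child contributes at most $-\lambda p/4$, and recovery of $z$ contributes $1$. As $\lambda pM/4\ge9w$, we find $\cL\psi/\psi\le1+y/5-9w$. Therefore
\[
\cL\psi+4w\psi\le e^{-y/16}(1+y/5-5w)^+\le\tfrac{16}5e^{-(25w-5)/16}\le e^{-w}.
\]

For the last claim we may assume that $z$ is healthy, so that $1-\psi\le p\sum_x(1-\psi_x)$. Suppose that each child is infected by time $t$, within its own hub, with probability at least $\varepsilon(1-\psi_x)$, where $\varepsilon\le1$. The children act independently, so by \eqref{eq_path} the root is infected by time $t+1$ with probability at least
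\[
\tfrac12\min\Big(1,\frac{\varepsilon\lambda}{5p}(1-\psi)\Big)\ge\frac{\varepsilon}{2e^j}(1-\psi).
\]
In a moderate hub, $e^j\le w^4\le(AL)^4$. So $j<\lfloor L\rfloor$, and the children have weights less than $j+1\le w/2$. The hub thus has height at most $\log_2(AL)\le L$, and the total factor lost is at most $(2(AL)^4)^{\log_2(AL)}\le1/\lambda$.
\end{proof}

The process on a hub dies out, and $\psi(\{z\})\le\frac12$. Integrating \eqref{eq_drift} therefore gives
\begin{equation}\label{eq_onehub}
G(z,z)\ge e^w/2.
\end{equation}

\subsection{Big hubs}

We observe big hubs in \emph{windows} of length $D=3D_0$, where $D_0=\lceil\lambda^{-5}\rceil$. Put $\ell=\lceil L\rceil$. A big hub is \emph{active} if $\psi\le e^{-w/3}$, and it \emph{emits} in the window $[0,D]$ if its root is infected for at least half of $[\ell,\ell+1]$.

\begin{proposition}\label{prop_big}
Consider a big hub of weight $w$.
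\begin{enumerate}
\item If it is active at time $0$, then it is active at time $D$ except with probability $3e^{-w/6}$.
\item If it is active at time $0$, then it both emits and is active at time $D$ except with probability $\exp(-\lambda^8w)$.
\item Suppose that $k\ge1$ outside neighbours of the root have prescribed infected periods, each covering at least half of some interval $[l,l+1]\subset[0,D]$ with $l$ an integer. Then the hub is active at time $D$ except with probability $\exp(-\lambda^8\min(k,w))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I_t$ be the time for which the root has been infected up to time $t$. By \eqref{eq_drift}, the process $\psi(\xi_t)\exp(4w\min(I_t,\frac16))$ has drift at most $e^{-w/3}\le1/D$. Outside infections only decrease it. So from any initial state, by Markov's inequality,
\begin{equation}\label{eq_activate}
\P\big(I_D\ge\tfrac16,\text{ not active at time }D\big)\le2e^{-w/3}.
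\end{equation}

Next suppose $\psi(\xi_0)\le e^{-w/6}$. Then $\sum_x(1-\psi_x)\ge w/2$ by \eqref{eq_psi}. By Lemma~\ref{lem_psi} each child, using only its own hub, is infected throughout $[\ell,\ell+1]$ with probability at least $\lambda e^{-\ell-1}(1-\psi_x)$. These events are independent. If $N$ of them occur, the root receives infection at rate $\lambda N$ in this interval. Lemma~\ref{lem_input} then gives
\begin{equation}\label{eq_emit}
\P(\text{no emission})\le\E e^{-c_0\lambda N}\le\exp(-\lambda^4w).
\end{equation}

Start from an active state. As $\psi(\xi_t)-te^{-w}$ is a supermartingale, $\psi$ stays below $e^{-w/6}$ on $[0,D]$ except with probability $2e^{-w/6}$. While it does so, we can apply \eqref{eq_emit} in each of at least $\lambda^{-4}$ consecutive intervals of length $\ell+1$. Hence $\P(I_D<\frac16)\le2e^{-w/6}+e^{-w}$, and \eqref{eq_activate} gives (i).

Because $w\ge100L$, we have
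\begin{equation}\label{eq_absorb}
e^{-y}+3e^{-w/6}\le e^{-\lambda y}\qquad\text{for }\lambda^7\le y\le\lambda w.
\end{equation}
So (ii) follows from (i) and \eqref{eq_emit}.

In (iii), some $k'\ge k/D$ of the neighbours share the same unit interval. At least $k'/4$ of these are infected on a set of times of measure at least $\frac13$. By Lemma~\ref{lem_input} we have $I_D\ge\frac16$ except with probability $\exp(-c_0\lambda k'/4)\le\exp(-\lambda^7\min(k,w))$. We conclude by \eqref{eq_activate} and \eqref{eq_absorb}.
\end{proof}

\section{A line of unequal sites}\label{sec_line}

Consider independent oriented bond percolation on $\{0,\dots,N\}\times\mathbb Z$. From $(i,n)$ there is a vertical bond to $(i,n+1)$. There is also a diagonal bond, to $(i+1,n+1)$ if $n$ is even and to $(i-1,n+1)$ if $n$ is odd. Two paths cannot exchange their order without meeting, and we refer to this as planarity. We assume that the sites $i$ and edges $e=\{i,i+1\}$ carry numbers $\omega_i\ge0$ and $\kappa_e\ge\kappa_0$ such that:
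\begin{itemize}
\item each vertical bond at $i$ is closed with probability at most $e^{-\omega_i}$;
\item from either end of $e$ and at any time, the other end is reached in at most two steps, using no other site, with probability at least $e^{-\kappa_e}$.
\end{itemize}

\begin{proposition}\label{prop_line}
There are absolute constants $k$ and $\kappa_0$ such that, for every integer $t\ge1$,
\[
\P(\text{no open path from time $0$ to time $t$})\le t\exp\Big(-\frac14\sum_i\omega_i+3k\sum_e\kappa_e+k\Big).
\]
\end{proposition}

The bound does not depend on how the sites are arranged. Such behaviour is predicted by strong disorder renormalisation \cite{HIV}, which inspired the proof. See \cite{NV} for a multiscale argument in an i.i.d.\ environment.

Take $k=2\cdot10^6$, then a large constant $g_0$, and $\kappa_0=g_0$. View the line as a string whose letters are alternately sites and edges, and call its substrings \emph{words}. Give site $i$ the value $\lfloor\omega_i/4k\rfloor$ and edge $e$ the value $-2\kappa_e$. For a word $I$, let $V(I)$ be the sum of the values, $s(I)$ the sum of their absolute values, and
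\[
V^*(I)=V(I)+s(I)^{2/3}.
\]
Note that $V^*\le2s$. A \emph{vertical path} in $I$ is an open path using only sites of $I$. Let $W(I)\ge0$ be the largest number such that every time interval, of any length $t\ge1$, is spanned by a vertical path in $I$ except with probability $te^{-W(I)}$. The proposition follows from the claim that
\begin{equation}\label{eq_claim}
W(K)\ge kV^*(K)\quad\text{for every word }K.
\end{equation}
This is clear for a single site, since $W\ge\omega_i$. So fix a word $K$ containing an edge, and assume \eqref{eq_claim} for all its proper subwords.

\subsection{Crossing a word}

A word spans an interval of sites, in which we include both ends of each of its edges. A \emph{crossing} is an open path inside this interval from one end to the other. Our bounds on crossings hold for both directions and every starting time. By the Markov property at the first arrival time, we can concatenate crossings, adding the times and multiplying the probabilities.

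A word is \emph{$g$-tame} if all its subwords, including itself, have $V^*\le g$. A \emph{$g$-peak} is a minimal word which is not $g$-tame.

\begin{lemma}\label{lem_tame}
Let $g\ge g_0$. A $g$-tame word $I$ has $V(I)\le2g-s(I)/(9\sqrt g)$. A $g$-peak $U$ begins and ends with a site and has $s(U)\ge g/2$. If it is not a single site, then $s(U)\le1000g^{3/2}$, and deleting its last letter leaves a $g$-tame word $U^-$ with $V(U^-)\ge-100g$.
\end{lemma}

\begin{proof}
Cut $I$ from the left into shortest pieces with $s\ge S:=(2g)^{3/2}$, and a remainder. A piece with $s\le3S$ has $V\le g-S^{2/3}=-g\le-s/(9\sqrt g)$. In a piece with $s>3S$, the last letter is an edge accounting for at least two thirds of $s$, so $V\le-s/3$. The remainder has $V\le g\le2g-s/(9\sqrt g)$.

Appending an edge to a word cannot increase $V^*$, so a peak has sites at both ends. Also $g<V^*(U)\le2s(U)$. If $U$ is not a single site, its last letter has value at most $g$, and so $V(U^-)\ge-s(U)^{2/3}$. The first claim applied to $U^-$ gives $s(U)\le g+9\sqrt g\,(2g+s(U)^{2/3})$, which forces $s(U)^{2/3}\le100g$.
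\end{proof}

Write $s=s(K)$, and let $F$ be the largest value of $-V$ on a subword of $K$.

\begin{lemma}\label{lem_cross}
Let $h=2\cdot10^4(F+s^{2/3})$. Then $K$ is crossed within time $e^h$ with probability at least $e^{-h}$.
\end{lemma}

\begin{proof}
Put $b=100$ and let $n(I)$ be the number of edges in $I$. We first prove the following for the scales $g=12^jg_0$, by induction on $j$.
\begin{quote}
$\mathsf P(g)$: every $g$-tame subword $I$ of $K$ is crossed within time $n(I)e^{bg}$ with probability at least $e^{V(I)-bg}$.
\end{quote}
For $g=g_0$, every site of $I$ has value at most $\kappa_0$. So $V(I)\le g_0-\sum_{e\in I}\kappa_e$, and it is enough to cross the edges one by one.

Assume $\mathsf P(g)$. By Lemma~\ref{lem_tame}, a $g$-peak $U$ is crossed within time $n(U)e^{bg}\le e^{2bg}$ with probability at least $e^{-2bg}$. If the word to be crossed is itself a $g$-peak, this bound suffices for everything below. Otherwise its peaks are proper subwords of $K$, and so have $W(U)\ge kg$.

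Any word can be written as $Q_0U_1Q_1\cdots U_mQ_m$, where the $U_l$ are $g$-peaks and the gaps $Q_l$ are $g$-tame and possibly empty. Indeed, let $U_1$ be the shortest suffix that is not tame of the shortest prefix that is not tame, and repeat. For $l\ge1$ call $Q_l$ \emph{long} if it has a prefix with $V<-4bg$. In that case write $Q_l=Q_l'Q_l''$ with $Q_l'$ the shortest such prefix, and otherwise put $Q'_l=Q_l$. Removing $Q_0$ and the words $Q_l''$ splits the word into \emph{runs} $U_iQ_i\cdots U_jQ_j'$, in which only the last gap can be long.

\smallskip
\emph{Crossing a run.} The \emph{steps} of the run are the words $U_lQ_lU_{l+1}$ for $i\le l<j$, and $U_jQ_j'$. By Lemma~\ref{lem_tame} each step has at most $Cg^{3/2}$ edges. So step $l$ is crossed within time $e^{2bg}$ with probability at least $\exp(V(Q_l')-5bg)$. Divide time into consecutive intervals of length $t_1=\lceil2e^{11bg}\rceil$, numbered $i-1,\dots,j$, and require:
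\begin{itemize}
\item a crossing of $U_i$ from the starting point, in interval $i-1$;
\item for each $l$, a vertical path in $U_l$ spanning intervals $l-1$ and $l$;
\item for each $l$, a crossing of step $l$ at some time within interval $l$.
\end{itemize}
By planarity these paths join up to cross the run. Each vertical path exists with probability at least $1-2t_1e^{-kg}\ge\frac12$. Interval $l$ allows $e^{9bg}$ independent attempts, so step $l$ is crossed in it with probability at least $\frac12\min(1,\exp(V(Q_l')+4bg))$. With $r=j-i+1$, Harris' inequality shows that the run is crossed within time $2rt_1$ with probability at least
\begin{equation}\label{eq_run}
e^{-2bg-2r}\min\big(1,e^{V(Q_j')+4bg}\big).
\end{equation}

\emph{The induction step.} Let $I$ be $12g$-tame. By Lemma~\ref{lem_tame}, for large $g_0$ each of its runs has
\[
V(U_i\cdots U_j)\le24g-\frac{rg/2}{9\sqrt{12g}}\le24g-2r.
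\]
If $Q_j$ is long, \eqref{eq_run} is therefore at least $\exp(V(\text{run})+bg)$. This surplus pays for the loss $e^{-bg}$ when we cross $Q_j''$ using $\mathsf P(g)$. Only the final run can end with a gap which is not long, and for it \eqref{eq_run} is at least $\exp(V(\text{run})-3bg)$. Including $Q_0$, we cross $I$ with probability at least $e^{V(I)-4bg}$. We may assume $n(I)\ge1$, so that $m\le2n(I)$ and the time used is at most $n(I)(e^{bg}+4t_1)\le n(I)e^{12bg}$. This proves $\mathsf P(12g)$.

\smallskip
\emph{Crossing $K$.} Let $g$ be the smallest scale with $g\ge\max(F,s^{2/3})$. As $F\ge g_0$, we have $g\le12(F+s^{2/3})$. At this scale $V(Q_0)\ge-g$, no gap is long, and there are at most $2s/g\le2\sqrt g$ peaks. By $\mathsf P(g)$ and \eqref{eq_run}, we cross $K$ with probability at least $e^{-4bg}$ within time $se^{12bg}\le e^{13bg}$. Finally $13bg\le h$.
\end{proof}

\subsection{Merging two words}

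We complete the proof of \eqref{eq_claim} by multiplying the lifetimes of two parts of $K$, an idea used in \cite{MMVY,SV}. Let $I,J$ be disjoint proper subwords of $K$, possibly empty, and put
\[
y=kV^*(I)^++kV^*(J)^+\le2ks.
\]
Divide time into intervals of length $\Delta=\lceil e^h\rceil\lceil e^h(y+1)\rceil$. By Lemma~\ref{lem_cross}, each interval contains crossings of $K$ in both directions except with probability $e^{-y}$. By independence and the induction hypothesis, each pair of consecutive intervals is spanned by a vertical path in $I$ or in $J$ except with probability $4\Delta^2e^{-y}$.

Two consecutive such vertical paths share an interval. If they do not meet there, then by planarity one of the two crossings leads from the earlier path to the later one, staying between them. So they join up into one long vertical path in $K$. As $\log(4\Delta^2+1)\le5h$ for large $g_0$, a union bound gives
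\begin{equation}\label{eq_merge}
W(K)\ge kV^*(I)+kV^*(J)-10^5(F+s^{2/3}).
\end{equation}
There are now three cases.
\begin{enumerate}
\item Suppose $F\ge2s^{2/3}$. Write $K=IQJ$ with $V(Q)=-F$. Then $V^*(I)+V^*(J)\ge V^*(K)+F/2$, and \eqref{eq_merge} gives \eqref{eq_claim}.
\item Suppose $F<2s^{2/3}$ and no letter accounts for more than half of $s$. Write $K=IJ$ with $s(I),s(J)\ge s/4$. By concavity $V^*(I)+V^*(J)\ge V^*(K)+s^{2/3}/5$, and again \eqref{eq_merge} gives \eqref{eq_claim}.
\item Suppose $F<2s^{2/3}$ and some letter accounts for more than half of $s$. It must be a site $i$, since $s/2\ge2s^{2/3}$. Then $W(K)\ge\omega_i\ge2ks\ge kV^*(K)$.
\end{enumerate}
This proves Proposition~\ref{prop_line}.

\section{Networks of hubs}\label{sec_networks}

\begin{definition}
A \emph{network} at $z$ is a subtree $H\ni z$ of $T_z$ together with disjoint hubs in $T_z$, one rooted at each $v\in H$. Write $w_v$ for their weights, $H_x=H\cap T_x$, and $w(H_x)$ for the total weight on $H_x$. We require that every childless vertex of $H$ has a big hub, and that for every $v\in H$
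\begin{equation}\label{eq_load}
\sum_{x\text{ child of $v$ in }H}\frac1{w(H_x)}\le\lambda^{-3}(1+w_v).
\end{equation}
\end{definition}

A vertex with many children in $H$ has to serve many connections at once. Condition \eqref{eq_load} makes it reliable enough for these connections to be treated as independent.

\subsection{A network stores the infection}

\begin{proposition}\label{prop_network}
There is an absolute constant $B\ge1$, not depending on $A$, such that every network at $z$ has
\[
50\log G(z,z)\ge\val(H):=w(H)-BL|H|.
\]
\end{proposition}

\begin{proof}
We embed the percolation of Section~\ref{sec_line} in the contact process, with one time step for each window of length $D=3D_0$.

\smallskip
\emph{The line.} The depth-first tour of $H$ makes $2|H|-1$ visits: a first visit to each vertex, and another on returning from each of its children. Choose a residue modulo $D_0$ such that at most $2|H|/D_0$ visits occur at depths with this residue. The vertices at these depths whose hubs are not big are called \emph{waypoints}. A \emph{station} is a waypoint or a vertex with a big hub. A waypoint is active if it is infected, and emits if it is infected throughout $[\ell,\ell+1]$.

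The sites of the line are the visits to stations, in order, and its edges are the stretches of the tour between them. Every childless vertex is a station, so each stretch is a simple path, and it has at most $2D_0$ edges. We traverse the stretches forwards in even windows and backwards in odd windows. In each window, every directed edge of $H$ is then used at most once.

\smallskip
\emph{The bonds.} Give each visit a number $\mu$, equal to $\lambda^{13}$ with two modifications. We divide it by $w(H_x)$ if the visit is the return from a child $x$ other than a chosen child maximising $w(H_x)$. We also multiply it by $e^{-2D}$ at a waypoint. By \eqref{eq_load},
\begin{equation}\label{eq_coins}
\sum_{\text{visits to }v}3\mu\le
\begin{cases}
\lambda^9w_v&\text{if $v$ has a big hub},\\
\lambda^9e^{-2D}&\text{if $v$ is a waypoint},\\
\lambda^9&\text{otherwise}.
\end{cases}
\end{equation}
In each window, toss the following independent coins. A visit to a station has three coins of success probability $\mu$, called \emph{in}, \emph{out} and \emph{stay}. Any other visit has two coins of probability $\mu$. Each edge of a stretch except the last has a coin of probability $\lambda/3$. The first visit to a big hub $v$ has in addition a \emph{main} coin, which fails with probability $e^{-w_v/12}$.

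A vertical bond is open if its stay coin or its main coin succeeds. A diagonal bond is open if the out coin at its start, the in coin at its end and all coins in between succeed. These bonds are independent.

\smallskip
\emph{The coupling.} We couple the coins to the contact process so that the following property passes from each window to the next: every site reached by the percolation belongs to an active station. Within a window we reveal the marks in three stages. Each group of coins is given its correct law conditionally on everything revealed before, and any coin not mentioned is tossed independently. Note that coins of probability at most $\frac12$ and total probability $q$ all fail with probability at least $e^{-2q}$.

First, run each active station on its own marks. By \eqref{eq_coins} and Proposition~\ref{prop_big}(ii), we can arrange that a big hub emits and stays active whenever any of its in, out or stay coins succeeds. As $3e^{-w/6}\le e^{-w/12-\lambda^8w}$, Proposition~\ref{prop_big}(i) lets us arrange at the same time that it stays active whenever its main coin succeeds. A waypoint is treated in the same way, since it has no recovery in the window with probability $e^{-D}$.

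Second, consider a stretch $u_0,\dots,u_d$. Say it \emph{delivers} if $u_0$ is active and emits and, for $1\le l<d$, the vertex $u_l$ receives the infection from $u_{l-1}$ during $[\ell+l-1,\ell+l]$ and has no recovery in this unit interval or the next. Attach the two coins of the visit to $u_l$ to these two unit intervals. A vertex has no recovery in a given unit interval with probability $1/e$. So by \eqref{eq_coins} we can arrange that this happens whenever any coin attached to that vertex and interval succeeds, from whichever stretch. Each required arrow has conditional probability at least $1-e^{-\lambda/2}\ge\lambda/3$, and we couple it to the coin of its edge. If the stretch delivers, then $u_{d-1}$ is infected for at least half of $[\ell+d-1,\ell+d]\subset[0,D]$.

Third, consider an inactive station to which $m\ge1$ stretches deliver. Its own marks and the arrows into it have not been revealed. For a big hub, \eqref{eq_coins} shows that the $m$ corresponding in coins all fail with probability at least $\exp(-\lambda^8\min(m,w))$. So by Proposition~\ref{prop_big}(iii) we can arrange that it becomes active whenever one of them succeeds. The same holds for a waypoint, which becomes active with probability at least $\lambda e^{-D}/3$. An open bond from an active station now always ends at an active station, as required.

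\smallskip
\emph{The costs.} We may take $\omega_i=w_v/12$ at the first visit to each big hub $v$, and $\omega_i=0$ elsewhere. For an edge of the line we may take $\kappa_e=4\sum\log(1/\mu)$, summed over the visits of its stretch including both ends. This allows for one step of waiting, and it exceeds $\kappa_0$.

Let $\sum'$ denote a sum over the children which are not the chosen heaviest child of their parent. Since $\sqrt{y+y'}\le\sqrt y+\frac12\sqrt{y'}$ for $y'\le y$, we have
\[
\sqrt{w(H_v)}\le\sqrt{w_v}+\sum_{x\text{ child of }v}\sqrt{w(H_x)}-\frac12\sideset{}{'}\sum_{x\text{ child of }v}\sqrt{w(H_x)}.
\]
Summing over $v$ gives $\sum'\log w(H_x)\le\sum'\sqrt{w(H_x)}\le2\sum_v\sqrt{w_v}$. The factors $e^{-2D}$ contribute at most $12|H|$ to $\sum\log(1/\mu)$. Hence
\[
\sum_e\kappa_e\le CL|H|+C\sum_v\sqrt{w_v}.
\]
Hubs which are not big have weight less than $100L$. So Proposition~\ref{prop_line} holds with right-hand side $te^{-W}$, where $W=w(H)/50-CL|H|$.

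\smallskip
\emph{Returning to $z$.} It follows that from one of the at most $2|H|$ sites, the percolation is alive for a mean number of steps at least $e^W/(8|H|)$, counting step $0$. By \eqref{eq_path} and \eqref{eq_activate}, the infection started at $z$ activates the station of that site with probability at least $\frac12(\lambda/5)^{|H|}$, and we start the windows at this moment. Whenever a window begins with an active station, \eqref{eq_emit} and \eqref{eq_path} show that $z$ is infected for a mean time at least $\lambda^{C|H|}$ during the next $D+|H|+1$ units of time. Each instant is counted by at most $|H|+3$ windows. Thus $G(z,z)\ge\lambda^{C|H|}e^W$, which proves the proposition.
\end{proof}

\subsection{Finding a network}\label{ssec_find}

Fix $A=\max(200,8B)$, and put $a'=\lambda^2/(6000A)$ and $a=a'/e^2$. Evaluate $Z^\downarrow$ at $a$, and set $Y_z=(\log Z^\downarrow_z-2)^+$.

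\begin{proposition}\label{prop_find}
At every vertex $z$, the tree $T_z$ contains either a moderate hub rooted at $z$ of weight at least $AY_z$, or a network at $z$ of value at least $AY_z+BL$.
\end{proposition}

\begin{proof}
Assume this for the children of $z$. Call a child \emph{weak} if it satisfies the first alternative, and \emph{strong} otherwise. Put $y_x=\log(1+a'e^{Y_x})$ and
\[
u=\sum_{x\text{ weak}}a'e^{Y_x},\qquad y=\sum_{x\text{ strong}}y_x.
\]
By \eqref{eq_recursion} we have $Y_z\le(u+y-2)^+$.

\smallskip
\emph{The weak children.} A weak child whose hub has class $j$ satisfies $Y_x\le(j+1)/2$. If there are $M_j$ such children, then $u\le2a'\sum_jM_je^{j/2}$. As $\sum_{j\ge0}e^{-j/4}\le5$, some class has $10a'M_je^{j/2}\ge ue^{-j/4}$, that is
\[
\lambda^2e^jM_j/300\ge2Au\,e^{j/4}.
\]
So if $u\ge1$, the children of this class form a hub at $z$ of weight at least $2Au$. If $u<1$ we take the hub $\{z\}$. In both cases we have a hub at $z$ of weight $w\ge2A(u-1)^+$.

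Suppose $y<1$. Then $w\ge2AY_z$, and we are done if this hub is moderate. If not, it is big and forms a network on its own, of value $w-BL\ge AY_z+AL/4-BL\ge AY_z+BL$.

\smallskip
\emph{The strong children.} Suppose now $y\ge1$, and let $\nu_1\le\dots\le\nu_n$ be the values of the networks at the strong children. Let $m\ge0$ be the least integer with $\sum_{i>m}1/\nu_i\le m+1$. Then $m<n$. If $m\ge1$, minimality gives $n/\nu_m>m$. In either case
\[
\nu_1+\dots+\nu_m\le n.
\]
We give up the first $m$ networks and use their roots as leaves around $z$. This star is a hub of weight $\lambda^2m/300$, unless $m<30000\lambda^{-2}$. Equip $z$ with the heavier of this hub, if it exists, and the one found above. Then $m+1\le\lambda^{-3}(1+w_z)$. As the weight of a network exceeds its value, joining $z$ to the remaining networks gives a network $H$ which satisfies \eqref{eq_load}. Its value is
\[
\val(H)\ge w_z-BL+\sum_{i=1}^n(\nu_i-1)\ge AY_z-BL+\sum_{x\text{ strong}}\big(A(Y_x-y_x)+BL-1\big).
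\]
It remains to see that the last sum is at least $2BL$. If $Y_x\ge L$, then $y_x\le Y_x-L+1$ and the term of $x$ alone is at least $2BL$. If $Y_x<L$, then $y_x\le\lambda$ and the term is at least $BL-2$. If all strong children are of the second kind, there are at least $1/\lambda$ of them because $y\ge1$.
\end{proof}

Apply Proposition~\ref{prop_find} at the root $o$. By \eqref{eq_onehub} in the first case and Proposition~\ref{prop_network} in the second,
\[
G(o,o)\ge\tfrac12e^{Y_o}\ge\frac{Z_o(a)}{2e^2}\ge\frac{Z_o(a)}{15}.
\]
This completes the proof of the main theorem.

\section{Local survival}\label{sec_local}

We prove Corollary~\ref{cor_local}. If $5\lambda^2<a_c$, then $G(o,o)<\infty$ almost surely. This is also the mean number of recoveries of the root, so there is no local survival.

For the other direction we adapt a criterion which is classical on regular trees, see \cite{LS} and \cite[Part I.4]{Lig}. Given the tree, let $\pi(v)$ be the probability that the process started at $o$ and confined to the first $|v|$ generations ever infects $v$.

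\begin{lemma}\label{lem_criterion}
If $\E\sum_{|v|=r}\pi(v)^2>1$ for some multiple $r$ of $p$, then there is local survival.
\end{lemma}

\begin{proof}
The sum still has mean $m>1$ if we count only infections before some integer time $t_0$. By the strong Markov property and self-similarity, the corresponding sum for generation $jr$ and time $jt_0$ has mean at least $m^j$. A newly infected vertex is still infected at the next integer time with probability at least $1/e$. So for large $j$ there is an integer $t\le jt_0$ for which the confined process has
\[
\E\sum_{|v|=jr}P_t(o,v)^2\ge m^j/(ejt_0)^2>1.
\]
Run two independent processes $\xi,\xi'$ on the same tree. Keep the vertices of generation $jr$ which are infected at time $t$ in both confined processes, and repeat in their subtrees. This gives a supercritical Galton--Watson process, so $\inf_n\P(\xi_{nt}\cap\xi'_{nt}\ne\varnothing)>0$. By duality this probability equals $\P(o\in\xi_{2nt})$.
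\end{proof}

Let $a>a_c$ and $\lambda=\sqrt{a/c}$. The tree contains a ray with positive probability, so $\lambda_2\le2$ by the classical results in one dimension \cite{Lig}. It therefore suffices to prove local survival at $\lambda$ when $\lambda\le1$.

As $Z_o(a)=\infty$ with positive probability, there is $q>0$ such that for every $K$ we can find $N$ with the following property. With probability at least $q$, generation $p$ has at least two vertices, and the first of them is the top of a subtree with at most $N$ vertices and $Z^\downarrow\ge K$. Repeat this requirement $n$ times, each time below the second vertex. With probability at least $q^n$ we obtain a subtree $T'$ of depth at most $np+N$ and size $O(n)$, in which $Z_o(a)\ge(a^{2p}K)^n$.

By monotonicity $\E\zeta\le t/\P(\zeta\le t)$ for every $t$. So by the main theorem, the fully infected $T'$ survives to time $t=(a^{2p}K)^n/30$ with probability at least $\frac12$. By additivity and \eqref{eq_path}, the process from $o$ survives in $T'$ to time $t$ with probability at least $\beta=(\lambda/5)^{np+N}/(2|T'|)$.

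Choose an integer $M\ge2$ with $q\,\bar m^{M-1}(\lambda/5)^{2p}>1$, where $\bar m$ is the mean size of generation $p$. Then choose $K$ with $a^{2p}K\ge2(5/\lambda)^{2Mp}$, and put $r=Mnp$ with $n$ large. While $T'$ holds any infection, a given vertex $v$ of generation $r$ is infected within time $2r$ with probability at least $(\lambda/5)^{2r}$. Hence
\[
\pi(v)\ge\beta-\big(1-(\lambda/5)^{2r}\big)^{\lfloor t/2r\rfloor}\ge\beta/2.
\]
The subtree below the last of the second vertices has not been examined, and it has on average $\bar m^{(M-1)n}$ vertices in generation $r$. So $\E\sum_{|v|=r}\pi(v)^2\ge q^n\bar m^{(M-1)n}\beta^2/4$, which exceeds $1$ for large $n$. Lemma~\ref{lem_criterion} completes the proof.

\appendix
\section{A lemma on a vertex infected from outside}\label{appendix}

\begin{lemma}\label{lem_input}
There is an absolute $c_0>0$ with the following property. Let $J$ be a subset of a unit time interval with measure at least $\frac13$. Suppose a vertex recovers at rate $1$ and receives infection at rate at least $r$ during $J$. Then it is infected for at least half of $J$, except with probability $e^{-c_0r}$.
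\end{lemma}

\begin{proof}
Take the interval to be $[0,1]$. Let $\xi_t\in\{0,1\}$ be the state of the vertex, and $O_t$ the time it spends healthy in $J\cap[0,t]$. Then $(2-\xi_t)\exp(rO_t/2-t)$ is a supermartingale, so the failure probability is at most $2e^{1-r/12}$. This suffices for $r\ge50$. For $r<50$, it is enough to have no recovery in $[0,1]$ and an infection in the first half of $J$. This has probability at least $e^{-1}(1-e^{-r/6})$, which is at least $c_0r$ for small $c_0$.
\end{proof}

\end{document}
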